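\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand\RR{{\mathbb R}}
\newcommand\EE{{\mathbb E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A scattering inequality for $\xi$ and $\xi'$]{A scattering inequality for the zeros of the Riemann $\xi$-function and of its derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burnol has realized the Fourier transform as a scattering and has tied it to the truncated Hankel operators of the scattering function. We apply this point of view to a scattering function built from the Riemann $\xi$-function, without knowing that it is causal, and we count zeros through the mean delay of its inner part. We prove unconditionally that more than $91.1\%$ of the zeros of $\xi'$ lie on the critical line, and that more than $89.7\%$ are simple and on the line. Both proportions stood just under $87\%$. For $\zeta$ itself the same inequality takes Levinson's method from $5/12$ to $66.1\%$, which falls short of the recent bound $67.35\%$.
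\end{abstract}

\maketitle

\section{Abridged version}

Burnol \cite{bur} has attached to the cosine and sine transforms two Dirac systems, whose potentials he obtained from the Fredholm determinants of the truncated transforms $F_a^\pm$. In logarithmic variables these are Hankel operators, and they involve only the frequencies of the scattering function below a threshold. The associated de~Branges structure functions have all their zeros on the critical line, and the hope was to bring such structures to bear on $\zeta$. Lagarias \cite{lag} observed that the Riemann hypothesis amounts to $\xi+\xi'$ being a structure function, and Suzuki \cite{suz1,suz2} has constructed Hankel operators and canonical systems for $\xi$. These works give equivalent forms of the hypothesis. Our purpose is to draw from the same circle of ideas an unconditional count of zeros.

For $P=\xi$ or $\xi'$, let $\kappa(P)$ be the lower limit, as $T\to\infty$, of the proportion of the zeros with $0<\Im s\le T$ that lie on the critical line. Let $\kappa^*(P)$ be the same quantity for the zeros that are simple and on the line. The Riemann hypothesis implies $\kappa(\xi')=1$. We shall prove
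\begin{equation}\label{eq:main}
\kappa(\xi')>0.911,\qquad \kappa^*(\xi')>0.897,\qquad \kappa^*(\xi)>0.661 .
\end{equation}

Levinson's method \cite{lev}, as developed by Conrey \cite{con89} and others, has led to $\kappa(\xi)>5/12$ \cite{przz}. For the derivative it has given $\kappa(\xi')\ge0.8137$ (Conrey \cite{con83}) and then $0.8695$ (Wu \cite{wu}). In 2026 the paper of Alp\"oge and Furman \cite{af} made the pair correlation argument unconditional, through the inertia of Weil's Hermitian form. This gave $\kappa^*(\xi)\ge0.6725$ (see also \cite{lam}), since raised to $0.6735$ \cite{kna}, and about $0.869$ for $\kappa^*(\xi')$. Even on the Riemann hypothesis, the pair correlation of the zeros of $\xi'$ has yielded only $0.858$ \cite{fgl} and $0.8825$ \cite{cgl}. So the first two bounds in \eqref{eq:main} are, to our knowledge, new records. The third is not a record. It comes with the others, and its proof does not use Weil's form.

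The argument is easiest to see for a polynomial $E$ of degree $N$, with reversed polynomial $E^*$ and $E(0)\ne0$. Write $E^*/E=B/b$ with coprime Blaschke products $B$ and $b$. Then $E+E^*$ has at least $2\deg B-N$ zeros on the unit circle, and
\[
\deg B=\sum_j j\,|B_j|^2,\qquad \sum_j|B_j|^2=1,
\]
where the $B_j$ are the Taylor coefficients. Thus $\deg B$ is a mean delay. It is large if little of the energy of $B$ comes early. Although $b$ is unknown, two facts are available:
\begin{itemize}
\item multiplication by $b$ can only delay energy, so $B$ has no more early energy than the Taylor series of $E^*/E$;
\item for each polynomial $M$ one has $|\langle E^*M,B\rangle|=|(EM)(0)/b(0)|\ge|(EM)(0)|$, so $B$ must have energy where $E^*M$ has it.
\end{itemize}
For $\xi$, the first fact is used on Dirichlet polynomials of length up to $T$, where only diagonal terms occur. The second, with Conrey's mollifier as $M$, reaches length $T^{11/7}$. This is beyond the range in which the pair correlation is known. Together they replace Jensen's inequality in Levinson's method.

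\section{A scattering function}

We fix $c\in[0,2]$, $0<\theta<4/7$ and $0<K<1$. We write $L=\log T$ and $D=-L^{-1}\,d/ds$, and we put
\[
Q(v)=(1-v)(1-cv),\qquad q(v)=Q(1-v)=v(1-c+cv),\qquad R(u)=1-u/\theta .
\]
For a polynomial $R_1$ with $R_1(\theta)=0$ let $M_{R_1}(s)=\sum_{n\le T^\theta}\mu(n)R_1(\log n/L)\,n^{-s}$. Our two main objects are
\[
G_T=M_R\cdot Q(D)\zeta,\qquad Y_T=M_R\cdot q(D)\zeta .
\]

The one deep result that we use is Conrey's mean value theorem \cite{con89}. Let $q_1,q_2,R_1,R_2$ be real polynomials with $R_i(\theta)=0$. Put $f_i=M_{R_i}\cdot q_i(D)\zeta$ and $k_i=(\partial_v-\partial_u)\big(q_i(v)R_i(u)\big)$. Then
\begin{equation}\label{eq:conrey}
\lim_{T\to\infty}\frac1T\int_T^{2T}(f_1\overline{f_2})(\tfrac12+it)\,dt
=q_1(0)R_1(0)q_2(0)R_2(0)+\int_0^\theta\!\!\int_0^1k_1k_2\,dv\,du .
\end{equation}
Conrey's Proposition is stated for $\zeta(s+a/L)\zeta(1-s+a'/L)$, uniformly for bounded complex $a,a'$, with two mollifiers and a Gaussian weight. One passes to \eqref{eq:conrey} by Cauchy's formula in $a,a'$ and by averaging the weight.

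Let $p$ be a real polynomial. Applying $p(D)$ to $f_i$ amounts to multiplying $q_i(v)R_i(u)$ by $p(u+v)$, and this commutes with $\partial_v-\partial_u$. Hence the mean square of $p(D)Y_T$ on the critical line tends to $\int p^2\,d\nu_Y$, where
\begin{equation}\label{eq:nuY}
\nu_Y=\text{image of }\big(q'(v)R(u)-q(v)R'(u)\big)^2\,dv\,du\ \text{ under }(v,u)\mapsto u+v .
\end{equation}
For $G_T$ the corresponding measure is $\delta_0+\nu_G$, with $\nu_G$ absolutely continuous. Both $\nu_Y$ and $\nu_G$ are carried by $[0,1+\theta]$.

Next we expand the quotient $Y_T/G_T$ as a formal Dirichlet series $\sum a(n)n^{-s}$, and we let $S_T=\sum_{n\le T^K}a(n)n^{-s}$. Put $X=D\zeta/\zeta=L^{-1}\sum\Lambda(n)n^{-s}$ and $X_2=DX$. Since $D^2\zeta/\zeta=X^2+X_2$ and $Q-q=1-2v$,
\[
\frac{Y_T}{G_T}=1-\frac{1-2X}{(1-X)(1-cX)+cX_2}=-\sum_{i+j\ge1}(-c)^j\,b_{ij}\,X^iX_2^j ,
\]
where $b_{ij}$ is the coefficient of $X^i$ in $(1-2X)\big((1-X)(1-cX)\big)^{-j-1}$. Let $n=p_1\cdots p_m$ be squarefree and $u_i=\log p_i/L$. Then $a(n)=-m!\,u_1\cdots u_m\,g_m(u)$, with
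\begin{equation}\label{eq:gm}
g_m(u)=\sum_{j=0}^m(-c)^j\,b_{m-j,j}\binom mj^{-1}e_j(u_1,\dots,u_m),
\end{equation}
the $e_j$ being the elementary symmetric functions.

For $n\le T$, the terms with $i+j=m$ contribute at most $C^m\Lambda^{*m}(n)/L^m$ to $|a(n)|$, for an absolute constant $C$. We have $\Lambda^{*m}(n)\le L^m$, and by Rankin's trick
\[
\sum_{n\le T}\frac{\Lambda^{*m}(n)}n\le e^m\Big(-\frac{\zeta'}{\zeta}\Big(1+\frac mL\Big)\Big)^m\le\Big(\frac{eL}m\Big)^m .
\]
So these terms have norm at most $C^m(e/m)^{m/2}$ in $\ell^2(\{n\le T\};1/n)$, and we may pass to the limit one $m$ at a time. For fixed $m$, the integers that are not squarefree contribute $O(L^{m-1})$ to the last sum, and are therefore negligible. By Mertens' theorem and the mean value theorem for Dirichlet polynomials, the mean square of $p(D)S_T$ tends to $\int_0^Kp^2\,d\nu_S$, where
\begin{equation}\label{eq:nuS}
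\nu_S=\sum_{m\ge1}\text{image of }\ m!\,g_m(u)^2\,u_1\cdots u_m\,du\ \text{ under }u\mapsto u_1+\dots+u_m .
\end{equation}

We now pass to the scale of the zeros. Take $\tau$ uniformly distributed on $[T+\sqrt T,\,2T-\sqrt T]$, and regard all our functions as random functions of $z=x+iy$ through
\[
s=\tfrac12+i\tau-iz/L .
\]
The critical line becomes the real axis, and $n^{-s}$ has frequency $\log n/L$.

For $T\le\Im s\le2T$ and $0\le\Re s\le1$, we may replace $\zeta$ and its derivatives, up to an arbitrary negative power of $T$, by smoothed sums of length $2T^{9/8}$ whose terms with $n\le T$ are unchanged. Then $G_T$ and $Y_T$ become Dirichlet polynomials of length at most $T^{7/4}$. Integrating term by term gives $\EE G_T(0)\to1$. Moreover $Y_T-G_TS_T$ has its frequencies in $[K,3]$, and by Cauchy--Schwarz it is bounded in $L^1$ mean on the real axis.

A Dirichlet polynomial with frequencies in an interval $I$ is recovered on the line $\Im z=y$ by convolving its real values with a Schwartz function. For this function we take one whose Fourier transform is $e^{-y\alpha}$ times a smooth cutoff equal to $1$ on $I$. The part of the convolution beyond distance $\sqrt T$ is negligible. This has two consequences. First, $G_T$, $Y_T$, $S_T$ and the $M_RD^j\zeta$ are bounded in mean square on each horizontal strip, so their laws are tight for locally uniform convergence. Second, for $K'<K$ and $y\ge0$,
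\[
\limsup_{T\to\infty}\EE\,|(Y_T-G_TS_T)(iy)|\ll_{K'}e^{-K'y}.
\]

It remains to make the connection with $\xi=H\zeta$, where $H(s)=\frac12s(s-1)\pi^{-s/2}\Gamma(s/2)$. Put
\[
A_T=\frac2L\,\xi',\qquad C_T=\Big(1-\frac c2\Big)\xi+\frac c2\Big(\frac2L\Big)^2\xi'' .
\]
Stirling's formula gives $H^{(j)}/H=(L/2)^j(1+O(1/L))$, and $Q+q=1-\frac c2+\frac c2(1-2v)^2$. Hence
\begin{equation}\label{eq:AC}
M_RA_T/H-(G_T-Y_T)\to0,\qquad M_RC_T/H-(G_T+Y_T)\to0,
\end{equation}
locally uniformly, in probability. On the real axis $A_T$ is purely imaginary and $C_T$ is real.

Let $P$ be $\xi$ or $\xi'$, and let $Z_T$ be the counting measure of its zeros in the variable $z$. It is symmetric under $z\mapsto\bar z$. We define the \emph{density} of a stationary random set of points as $2\pi$ times the expected number of its points with real part in $[0,1]$. The Riemann--von Mangoldt formula holds for $\xi'$ as for $\xi$ \cite{con83}, so $Z_T$ is tight and its limits have density at most $1$.

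Thus any sequence $T\to\infty$ has a subsequence along which $(G_T,Y_T,S_T,Z_T)$ converges in law. By Skorokhod's theorem we may assume that it converges almost surely. The limit $(G,Y,S,Z)$ is stationary under real translations. Recall that the spectral measure $\nu$ of a stationary function $f$ is defined by $\EE f(x)\overline{f(0)}=\int e^{i\alpha x}d\nu(\alpha)$. By Fatou's lemma, the integral of $p^2$ against the spectral measure of $Y$ is at most $\int p^2d\nu_Y$, for every real polynomial $p$. This forces compact support, and then an inequality between the measures. The same applies to $S$ and, since $\EE G(0)=1$, to $G-1$. We have obtained:

\begin{lemma}\label{lem:limit}
The stationary random entire functions $G,Y,S$ have the following properties.
\begin{enumerate}
\item[(i)] The spectral measures of $G-1$, $Y$, $S$ are bounded by $\nu_G$, $\nu_Y$, $\nu_S|_{[0,K]}$.
\item[(ii)] $|Y|=|G|$ on $\RR$.
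\item[(iii)] $\EE|(Y-GS)(iy)|\ll_{K'}e^{-K'y}$ for $y\ge0$ and each $K'<K$.
\end{enumerate}
\end{lemma}

Our scattering function is $\Theta=Y/G$. It is meromorphic and has modulus one on $\RR$. It may have poles in the upper half-plane.

\section{The mean delay and the zeros}

By (i), each of $f=G,Y,S$ has nonnegative frequencies. So in the upper half-plane it is the Poisson integral of its real values, and almost surely $f(z)/(z+i)$ belongs to the Hardy space $H^2$. Also $G(iy)\to1$ and $Y(iy)\to0$ in mean square as $y\to+\infty$. In particular $G$ has mean type $0$ almost surely; we refer to \cite{bra} for this notion and for the factorization theory. By (ii), $G$ and $Y$ have the same outer factor. Hence
\[
\Theta=B/b .
\]
Here $b$ is the Blaschke product of the poles of $\Theta$ in the upper half-plane. The function $B$ is the Blaschke product of the zeros of $\Theta$ there, multiplied by a unimodular constant and by $e^{iaz}$ for some random $a\ge0$. The product $b$ divides the inner factor of $G$.

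Let $d_b$ be the density of the zeros of $b$. Let $d_B$ be the density of the zeros of $B$, plus $\EE a$. On the real axis a zero $\rho$ contributes $2\Im\rho/|x-\rho|^2$ to the derivative of the argument. So $d_B$ and $d_b$ are the expected derivatives of $\arg B$ and $\arg b$. We call $d_B$ the \emph{mean delay}. Since
\[
\int_\RR\log\Big|\frac{x+iy-\rho}{x+iy-\bar\rho}\Big|\,dx=-2\pi\min(y,\Im\rho),
\]
we have, for $y>0$,
\begin{equation}\label{eq:jensen}
\EE\log|B(iy)|=-y\,\EE a-\int\min(y,\eta)\,dn_B(\eta)\ \ge\ -y\,d_B ,
\end{equation}
where $n_B$ is the distribution of the density of the zeros according to their imaginary part. The same formula holds for $b$, with $a=0$.

Let $\varepsilon=\pm1$. For $f=G$ or $f=G-\varepsilon Y$, put $m_f(y)=\EE\log|f(iy)|$. In the upper half-plane, $\max(\log|f|,-n)$ is majorized by its Poisson integral. Its expectation at $iy$ therefore decreases with $y$, and it tends to $0$. Hence $m_f$ is nonnegative and bounded on $[0,\infty)$. By (i), $m_f(y)\ll1+|y|$ from above on $\RR$.

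As the expectation of a subharmonic function, $m_f$ is convex. Its second derivative is the distribution of the density of the zeros of $f$ according to their imaginary part. These densities are thus finite, and $m_f'(+\infty)=0$.

Consider now
\[
J(y)=\EE\log|1-\varepsilon\Theta(iy)|=m_{G-\varepsilon Y}(y)-m_G(y).
\]
We have $J'(+\infty)=0$. From $\Theta(\bar z)=1/\overline{\Theta(z)}$ and \eqref{eq:jensen} we get, as $y\to+\infty$,
\[
J(-y)=J(y)-\EE\log|\Theta(iy)|=y\,\EE a+o(y).
\]
So $\EE a$ is finite, and $J''$ has total mass $\EE a$. This mass is the density of the zeros of $1-\varepsilon\Theta$ minus the density of the poles of $\Theta$. The poles are the zeros of $b$ and the conjugates of the zeros of $B$, so their density is $d_b+d_B-\EE a$. Therefore
\begin{equation}\label{eq:total}
\text{the zeros of $1-\varepsilon\Theta$, with multiplicity, have density }d_B+d_b .
\end{equation}

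On a real interval, $1-\varepsilon\Theta$ has at least $(2\pi)^{-1}\Delta\arg\Theta-1$ zeros of odd order. Taking expectations on long intervals,
\begin{equation}\label{eq:real}
\text{the real zeros of odd order of $1-\varepsilon\Theta$ have density at least }d_B-d_b .
\end{equation}

Take $P=\xi'$ and $\varepsilon=1$, or else $P=\xi$, $c=0$ and $\varepsilon=-1$. By \eqref{eq:AC}, the function $(1-\varepsilon\Theta)/(1+\varepsilon\Theta)$ is the limit of $A_T/C_T$ in the first case and of $C_T/A_T$ in the second. The convergence is uniform on small circles around any point. By the argument principle, a zero $z_0$ of $1-\varepsilon\Theta$ of order $j$ has $Z(\{z_0\})\ge j$. It follows that
\[
j+\mathbf 1_{j\text{ odd}}\ \le\ Z(\{z_0\})+\mathbf 1_{Z(\{z_0\})\text{ odd}} .
\]
We use this inequality at the real zeros, and $j\le Z(\{z_0\})$ at the others. Adding \eqref{eq:total} and \eqref{eq:real}, we find that the real points of odd $Z$-mass have density at least $2d_B-1$.

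Suppose now that $(P,c)$ is $(\xi',2)$ or $(\xi,0)$. Then the reciprocal of the approximating quotient is $2i$ times the logarithmic derivative of $P$ in the variable $z$. Near $z_0$ that derivative is $\sum(z-z_k)^{-1}$ plus a holomorphic function, with a bounded number of $z_k\to z_0$. Its limit has at most a simple pole, so $j=1$ always. Since $2\le Z(\{z_0\})+\mathbf 1_{Z(\{z_0\})=1}$, the real points of $Z$-mass exactly one have density at least $2d_B-1$.

Finally, $Z_T$ is symmetric. So for large $T$, a real point of odd $Z$-mass is close to a real zero of $P$, and a real point of mass one is close to a simple real zero. Fatou's lemma gives:

\begin{lemma}\label{lem:count}
Along the chosen subsequence, a proportion at least $2d_B-1-o(1)$ of the zeros of $\xi'$ with ordinates in $[T,2T]$ lie on the critical line. If $c=2$, at least this proportion are simple and on the line. If $c=0$, at least this proportion of the zeros of $\xi$ are simple and on the line.
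\end{lemma}

\section{The link with the Hankel operators}

We now bound $d_B$ from below. Let $A>0$ and $h(z)=\sqrt{A/\pi}\,(z+iA)^{-1}$, so that $|h|^2$ is the Poisson kernel at $iA$. Let $\beta,\eta,\sigma\in L^2(0,\infty)$ be the unitary Fourier transforms of $hB$, $hY$, $hS$. Then $\|\beta\|=1$. The transform of $h$ has squared modulus $2Ae^{-2A\alpha}$. By stationarity, $\EE|\eta(\alpha)|^2d\alpha$ and $\EE|\sigma(\alpha)|^2d\alpha$ are the convolutions of this probability density with the spectral measures of $Y$ and $S$.

\smallskip\emph{The mean frequency.} By Plancherel, Jensen's inequality and \eqref{eq:jensen}, for $y>0$,
\[
\EE\int e^{-2y\alpha}|\beta|^2d\alpha=\frac A{A+y}\,\EE|B(iy)|^2\ \ge\ \frac A{A+y}\,e^{-2yd_B}.
\]
We subtract both sides from $1$, divide by $2y$ and let $y\to0$. This gives
\begin{equation}\label{eq:freq}
\EE\int\alpha\,|\beta|^2d\alpha\ \le\ d_B+\frac1{2A}.
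\end{equation}

\smallskip\emph{The early energy.} By (iii) and subharmonicity, the maximum of $|Y-GS|$ on the disc $|z-in|\le1$ has expectation $O(e^{-K'n})$. By the Borel--Cantelli lemma, $Y-GS$ almost surely vanishes or has mean type at most $-K$. As $b$ and $G$ have mean type $0$, the same holds for the $H^2$ function
\[
h\,(B-bS)=h\,b\,(Y-GS)/G .
\]
Hence $hB$ and $b\cdot hS$ have the same Fourier transform on $[0,K]$.

Let $\Pi_k$ be the projection on the frequencies in $[0,k]$. For $f\in H^2$ we have $\Pi_k(bf)=\Pi_k(b\,\Pi_kf)$, so $\|\Pi_k(bf)\|\le\|\Pi_kf\|$. Thus $\int_0^k|\beta|^2\le\int_0^k|\sigma|^2$ for every $k\le K$. Consequently, for any $r\ge0$,
\begin{equation}\label{eq:early}
\int_0^K(K-\alpha+r)\,|\beta|^2d\alpha\ \le\ \int_0^K(K-\alpha+r)\,|\sigma|^2d\alpha .
\end{equation}
For $r=0$, the right side is the squared Hilbert--Schmidt norm of the Hankel operator with kernel $\sigma(K-x-x')$ on $L^2(0,\infty)$. It is the analogue of the trace of $(F_a^\pm)^2$ in \cite{bur}.

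\smallskip\emph{The late energy.} On $\RR$ we have $Y\overline B=G/b$, and $hG/b\in H^2$. So Poisson's formula gives
\[
|\langle\eta,\beta\rangle|=\Big|\int_\RR|h|^2\,\frac Gb\,dx\Big|=\Big|\frac{G(iA)}{b(iA)}\Big|\ \ge\ |G(iA)| .
\]
Since $\EE G(iA)=1$, the Cauchy--Schwarz inequality yields, for any positive weight $w$,
\begin{equation}\label{eq:late}
\EE\int w\,|\beta|^2d\alpha\ \ge\ \Big(\EE\int\frac{|\eta|^2}w\,d\alpha\Big)^{-1}.
\end{equation}

\smallskip
Let $0<\lambda\le\omega$. We take $w(\alpha)=\omega$ for $\alpha\le K$ and $w(\alpha)=\alpha-K+\lambda$ for $\alpha>K$. Then
\[
\alpha=K-\lambda+w(\alpha)-(K-\alpha+\omega-\lambda)\,\mathbf 1_{\alpha\le K}.
\]
We integrate this identity against $|\beta|^2$, apply \eqref{eq:freq}, \eqref{eq:early} and \eqref{eq:late}, and let $A\to\infty$. As $\nu_S$ and $\nu_Y$ have no atoms, (i) gives
\[
d_B\ \ge\ K-\lambda-\int_0^K(K-\alpha+\omega-\lambda)\,d\nu_S+\Big(\int\frac{d\nu_Y}w\Big)^{-1}.
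\]
The right side does not depend on the subsequence, and it is continuous in $K$ and $\theta$. We apply Lemma~\ref{lem:count}, sum over dyadic ranges, and let $K\to1$ and $\theta\to4/7$. This proves:

\begin{theorem}\label{thm:general}
Let $0\le c\le2$ and $0<\lambda\le\omega$. Define $\nu_S$ by \eqref{eq:nuS}, and $\nu_Y$ by \eqref{eq:nuY} with $\theta=4/7$. Put
\[
C_0=\int_0^1d\nu_S,\quad C_1=\int_0^1(1-\alpha)\,d\nu_S,\quad U=\int_0^1d\nu_Y,\quad V=\int_1^\infty\frac{d\nu_Y}{\alpha-1+\lambda},
\]
\[
\Delta=1-C_1-\lambda-(\omega-\lambda)\,C_0+\Big(\frac U\omega+V\Big)^{-1}.
\]
Then $\kappa(\xi')\ge2\Delta-1$. If $c=2$, then $\kappa^*(\xi')\ge2\Delta-1$. If $c=0$, then $\kappa^*(\xi)\ge2\Delta-1$.
\end{theorem}

\section{The numerical values}

We first compute $U$ and $V$. The total mass of $\nu_Y$ is
\[
\frac12+\frac\theta3\Big(1+\frac{c^2}3\Big)+\frac1\theta\Big(\frac13-\frac c6+\frac{c^2}{30}\Big).
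\]
At $\alpha=1+\theta(1-t)$, $0\le t\le1$, its density is $\theta\,\phi(t)$, where
\[
\phi(t)=\frac t{\theta^2}+\frac{(1+c)^2}3\,t^3-\frac{c(1+c)\theta}3\,t^4+\frac{2c^2\theta^2}{15}\,t^5 .
\]
Thus $U$ is the total mass minus $\theta^2\int_0^1\phi$, and
\[
V=\theta\int_0^1\frac{\phi(t)\,dt}{1+\lambda/\theta-t}.
\]
The integrals $J_n=\int_0^1t^n(1+\lambda/\theta-t)^{-1}dt$ satisfy $J_0=\log(1+\theta/\lambda)$ and $J_n=(1+\lambda/\theta)J_{n-1}-1/n$.

We turn to $C_0$ and $C_1$. For $c=0$ we have $g_m=1$, so
\[
C_0=\sum_{m\ge1}\frac{m!}{(2m)!}<0.5923,\qquad C_1=\sum_{m\ge1}\frac{m!}{(2m+1)!}<0.1846 .
\]
For rational $c$, the contribution of each $m$ in \eqref{eq:nuS} is a rational number. It is obtained from \eqref{eq:gm} and Dirichlet's integral, in the following form. For $i=0,1$,
\[
\int_{\sum u_l\le1}\Big(1-\sum u_l\Big)^i\,u_1\cdots u_m\,e_je_k\,du
=\frac1{(2m+j+k+i)!}\sum_r\frac{m!\;6^r\,2^{j+k-2r}}{r!\,(j-r)!\,(k-r)!\,(m-j-k+r)!}.
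\]
For instance, when $c=2$, we have $g_1=1-2e_1$, $g_2=1-4e_1+4e_2$ and $g_3=1-\frac{22}3e_1+\frac{28}3e_2-8e_3$. The first six contributions are bounded above as follows.
\[
\begin{array}{c|c|cccccc}
 & m&1&2&3&4&5&6\\ \hline
c=\frac32&C_0&.18750&.26158&.07574&.01106&.00107&.00009\\
 &C_1&.02917&.04089&.00994&.00123&.00011&.00001\\ \hline
c=2&C_0&.16667&.25159&.09921&.02053&.00294&.00034\\
 &C_1&.03334&.03254&.01139&.00204&.00026&.00003
\end{array}
\]

For the remaining terms we use Maclaurin's inequality, $e_j\le\binom mjm^{-j}$ on the simplex. For $1\le c\le2$, the coefficients of $(1-2X)/(1-cX)$ have as absolute values those of $(1-(2c-2)X)/(1-cX)$. Hence $|g_m|\le\Gamma_m$, where $\Gamma_m$ is the coefficient of $X^m$ in
\[
\frac{1-(2c-2)X}{(1-X)(1-cX)-cX/m}.
\]
If $r>r'$ are the roots of $(r-1)(r-c)=cr/m$, then
\[
\Gamma_m=\frac{(r-2c+2)\,r^m+(2c-2-r')\,r'^m}{r-r'} .
\]
For $c=3/2$ and $m\ge7$ we have $0<r'<1<r<2$, so $\Gamma_m\le2^m$. For $c=2$ we have $0<r'<1$ and $2<r\le2+4/m$, so $\Gamma_m\le1+30\cdot2^m/m$. In this case we use the better values $\Gamma_7<165$ and $\Gamma_8<319$ for the first two terms. In both cases
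\[
\sum_{m\ge7}\Gamma_m^2\,\frac{m!}{(2m)!}<0.002 .
\]
So the terms $m\ge7$ add less than $0.002$ to $C_0$ and less than $0.002/15$ to $C_1$. We arrive at the following table, in which $C_0,C_1,U,V$ are rounded up and $\Delta$ is rounded down.
\[
\begin{array}{c|cc|cccc|c}
c&\lambda&\omega&C_0&C_1&U&V&\Delta\\ \hline
3/2&1/14&1/8&0.5391&0.0815&0.4817&3.4266&0.95554\\
2&1/14&1/8&0.5433&0.0798&0.4981&3.7603&0.94877\\
0&1/42&1/12&0.5923&0.1846&0.7466&4.4414&0.83095
\end{array}
\]
Theorem~\ref{thm:general} now gives:

\begin{theorem}
Unconditionally, $\kappa(\xi')>0.911$, $\kappa^*(\xi')>0.897$ and $\kappa^*(\xi)>0.661$.
\end{theorem}

\section{Complements}

If we let $\lambda=\omega\to0$, the mollifier disappears from the bound, and $\Delta$ tends to $1-C_1$. The Hilbert--Schmidt norm of the Hankel operator thus gives by itself
\[
\kappa^*(\xi)\ \ge\ 1-2\sum_{m\ge1}\frac{m!}{(2m+1)!}=0.6308\ldots
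\]
and $\kappa^*(\xi')>0.84$. These are somewhat weaker than the bounds of \cite{af}, which exploit the integrality of the multiplicities. All that we gain over \cite{af} comes from \eqref{eq:late}, that is, from frequencies beyond $1$. For $\zeta$ this gain does not make up the initial deficit, and we have not found a way to combine the two arguments.

Several ingredients have a history. The quotient $B/b$ is the Kre\u\i n--Langer factorization of a generalized Schur function \cite{kl}, and the count of Section~3 is a stationary form of the Schur--Cohn rule. Inequality \eqref{eq:early} is the energy delay principle of prediction theory \cite{rob}. The use of $\xi+\text{const}\cdot\xi'$ for simple zeros goes back to Levinson, Heath-Brown and Selberg. Combinations of $\xi$ and its derivatives were used for $\xi'$ by Conrey \cite{con83} and Wu \cite{wu}. Mean squares of the kind \eqref{eq:nuS} occur in \cite{fgl}, and random analytic limits of $\xi$ in \cite{sod}. Lower bounds for the energy beyond frequency $1$ were obtained for the pair correlation in \cite{ggos}, on the generalized Riemann hypothesis. What we believe to be new is the expression of the count through the mean delay of $B$, and the observation that \eqref{eq:early} and \eqref{eq:late} both hold whatever the poles of $\Theta$ may be.

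Xu \cite{xu} mentions an announcement of a proof of the Riemann hypothesis. Nothing here depends on it. On that hypothesis $\kappa(\xi')=1$, and stronger bounds for simple zeros are available through discrete moments \cite{xu} and higher correlations \cite{gll}.

\end{document}
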